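\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
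\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Trialitarian hyperbolic manifolds and Endoscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed arithmetic hyperbolic $7$-manifold defined by a trialitarian group of type ${}^6D_4$.
Bergeron and Clozel proved that congruence manifolds of this type have first Betti number zero, whereas every other arithmetic hyperbolic manifold of dimension at least $4$ has a congruence cover with non-zero cohomology in all degrees.
We settle the remaining degrees: $Y$ has a congruence cover with $b_2,b_3,b_4,b_5>0$.
The proof compares an endoscopic part of the trace formula for $Y$ with the trace formula for an arithmetic hyperbolic $3$-manifold.

As an application, we show that $b_2$ and $b_3$ grow at least like $\mathrm{vol}^{5/14}$ and $\mathrm{vol}^{13/28}$ in suitable principal congruence towers.
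\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a totally real number field and let $G$ be an adjoint group of type ${}^6D_4$ over $k$.
Suppose that $G(k_{v_0})\cong\SO_0(7,1)$ for one infinite place $v_0$, and that $G(k_v)$ is compact for the other infinite places.
Then $G$ is anisotropic over $k$, and an arithmetic subgroup $\Gamma\subset G(k)$ acts cocompactly on the hyperbolic space $\HH^7$.
These are the \emph{trialitarian} lattices (see \cite[Section 2]{BSS}).

Fix a $\Gamma$-stable $\cO_k$-lattice in the Lie algebra of $G$.
For a non-zero ideal $\fa\subset\cO_k$, let $\Gamma(\fa)$ be the subgroup of $\Gamma$ acting trivially on this lattice modulo $\fa$, and set
\[
b_j(\Gamma(\fa)):=\dim H^j(\Gamma(\fa)\backslash\HH^7,\CC).
\]
In this paper, we determine the degrees $j$ in which congruence quotients of this type can have non-zero cohomology.

\subsection{Backgrounds}
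\subsubsection{\textbf{Cohomology of arithmetic hyperbolic manifolds}}
A problem going back to Thurston asks whether the Betti numbers of a closed hyperbolic manifold become positive in a finite cover.
For arithmetic manifolds defined by quadratic forms, Millson \cite{Mil} and Millson--Raghunathan \cite{MR} constructed non-zero classes from totally geodesic submanifolds.
The first Betti number of the manifolds defined by quaternionic skew-Hermitian forms was treated in \cite{Li}, \cite{LM} and \cite{RV}.
In dimension $3$, the problem was solved by Agol \cite{Agol}.

Using Arthur's work on classical groups, Bergeron and Clozel proved that an arithmetic hyperbolic manifold of dimension $n\geq4$ has a congruence cover with $b_j>0$ for every $0\leq j\leq n$, provided that it is not trialitarian \cite[Corollaire 1.8]{BC13}.
They later showed that the exception is necessary: a congruence subgroup of a trialitarian group has $b_1=0$ \cite{BC17}.

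This leaves the degrees $2,\dots,5$ for trialitarian lattices.
To our knowledge, it was not even known whether all congruence covers of a trialitarian manifold could be rational homology spheres.
The usual constructions do not apply.
The Euler characteristic is zero, and there are no totally geodesic hypersurfaces.
There is no quadratic or skew-Hermitian space over $k$ from which to form a classical theta lift.
Finally, every $k$-automorphism of $G$ is inner and preserves the orientation of $\HH^7$, so the Lefschetz numbers used in \cite{BLS} vanish.

\subsubsection{\textbf{Endoscopy}}
The stabilization of the trace formula writes the trace of a test function on $G(\A)$ as a sum over the endoscopic groups of $G$.
Since the work of Labesse and Langlands \cite{LL}, unstable test functions have been used to isolate one term of this sum.
For unitary groups, endoscopy has also been used to measure the growth of cohomology \cite{Mar}.

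The Galois action on the three ends of the Dynkin diagram of $G$ defines a cubic extension $L/k$, which has exactly one complex place.
The group $G$ has an endoscopic group $H$ isogenous to
\[
\SL_2\times\Res_{L/k}\SL_2 .
\]
Inner forms of the second factor define arithmetic hyperbolic $3$-manifolds.
Some of these carry classes of degree $1$ attached to Hecke characters, as in \cite{LSch} and \cite{Clo}.

\subsection{Main Result}
\subsubsection{\textbf{Non-vanishing in degrees 2 and 3}}
\begin{theorem}[Theorem \ref{thm:main}]\label{intro:thm:main}
For every arithmetic subgroup $\Gamma\subset G(k)$, there is an ideal $\fa$ such that
\[
b_j(\Gamma(\fa))>0\quad\text{for } j=2,3,4,5.
\]
\end{theorem}

Together with \cite{BC17} and \cite[Corollaire 1.8]{BC13}, this gives the following.

\begin{corollary}\label{intro:cor}
\begin{enumerate}
\item For $0\leq j\leq7$, some congruence subgroup of $G(k)$ has $b_j>0$ if and only if $j\neq1,6$.
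\item Every closed arithmetic hyperbolic manifold of dimension $n\geq4$ has a finite cover with $b_j>0$ for all $2\leq j\leq n-2$.
\end{enumerate}
\end{corollary}

\begin{remark}
The proof of Theorem \ref{intro:thm:main} uses the stabilization of the strongly regular elliptic terms and the fundamental lemma at almost all places.
It uses neither Arthur's classification nor the weighted fundamental lemma.
We prove nothing about the first Betti number of non-congruence subgroups.
\end{remark}

\subsubsection{\textbf{Sketch of proof}}
Up to an isogeny, a stable conjugacy class of $H$ is a pair of traces $(a,b)\in k\times L$.
We choose a Hecke operator $f_\fin$ on $G$ for which $H$ is the only endoscopic group that contributes.
Since $k$ is totally real, only finitely many values of $a$ occur, and we shrink the support of $f_\fin$ until one value is left.
The remaining sum over $b$ is the geometric side of the trace formula for $\SL_1(B)$, where $B$ is a quaternion algebra over $L$ ramified at all real places.

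At the place $v_0$ we use a function of the Hodge Laplacian on $j$-forms, whose transfer can be computed explicitly.
Letting this function concentrate at the eigenvalue $0$, we express the trace of $f_\fin$ on $H^j$ as a finite sum over automorphic representations of $\SL_1(B)$.
The trivial representation makes the sum non-zero for $j=2$.
A representation induced from a Hecke character makes it non-zero for $j=3$.

\subsection{Application}
The comparison prescribes $f_\fin$ only along the classes with a fixed value of $a$.
Varying $f_\fin$ in the transverse direction produces many different representations.

\begin{theorem}[Theorem \ref{thm:growth}]\label{intro:thm:growth}
Let $\Gamma\subset G(k)$ be an arithmetic subgroup and let $\fp\nmid2$ be a prime at which $G$ splits.
There are an ideal $\fa$ and a constant $c>0$ such that, for all large $n$,
\[
b_2(\Gamma(\fa\fp^n))\geq c\,[\Gamma:\Gamma(\fa\fp^n)]^{5/14}
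\quad\text{and}\quad
b_3(\Gamma(\fa\fp^n))\geq c\,[\Gamma:\Gamma(\fa\fp^n)]^{13/28}.
\]
\end{theorem}

In particular, every trialitarian manifold has finite covers with arbitrarily large $b_2$ and $b_3$.
We do not claim that the exponents are optimal.

\vspace{1em}
\textbf{Organization.}
Section \ref{sec:group} describes $H$ and its stable conjugacy classes.
Section \ref{sec:tf} states the trace formulas and constructs the local transfers.
In Section \ref{sec:test} we choose the test function on $\SL_1(B)$.
The main theorem is proved in Section \ref{sec:main}, and the growth estimate in Section \ref{sec:growth}.
Appendix \ref{app} contains the computations at the infinite places.

\subsection{Notations}
\begin{itemize}
\item $\A=k_\infty\times\A_\fin$ is the ring of adeles of $k$.
Places of $k$ are denoted by $v$ and places of $L$ by $w$.
We put $L_v=L\otimes_kk_v$.
For finite $v$, the ring of integers of $k_v$ is $\cO_v$.
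\item The group $\SO(7,1)$ is an outer form and $\SO(8)$ is an inner form of the split group.
Hence $L_{v_0}\cong\R\times\CC$, and $L_v\cong\R^3$ for the other infinite places.
The complex place of $L$ is $w_0$.
\item We fix a finite place $u$ which is inert in $L$, and a prime $\fp\nmid2$ at which $G$ splits.
Both exist by the Chebotarev density theorem.
The residue field at $\fp$ has $q$ elements.
\item $S_1$ is the finite set consisting of $u$ and the finite places at which $G$ is not quasi-split.
Note that $\fp\notin S_1$.
\item For a compact open subgroup $K\subset G(\A_\fin)$, we put
\[
Y_K=G(k)\backslash\big(\HH^7\times G(\A_\fin)/K\big),\qquad V^j=\varinjlim_KH^j(Y_K,\CC).
\]
By Hodge theory, $V^j$ is a semisimple admissible representation of $G(\A_\fin)$, and $(V^j)^K=H^j(Y_K,\CC)$.
\item For $m\geq1$, we put $\chi_m(x)=(x^m-x^{-m})/(x-x^{-1})$.
\end{itemize}

\section{Endoscopic group and Measure}\label{sec:group}
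\subsection{Root data}
Fix a pinning over $k$ of the quasi-split inner form of $G$, with maximal torus $T$ and Weyl group $W$ of order $192$.
Let $\alpha_0$ be the highest root and let $\alpha_1,\alpha_2,\alpha_3$ be the simple roots at the ends of the diagram.
These four roots are pairwise orthogonal.
The Galois group fixes $\alpha_0$, and it permutes $\alpha_1,\alpha_2,\alpha_3$ as it permutes the $k$-embeddings of $L$.

Let $\tilde T$ be the torus whose character lattice has the basis $x_i=\alpha_i^{1/2}$, $0\leq i\leq3$.
The $24$ roots of $G$ are
\begin{equation}\label{eq:roots}
x_i^{\pm2}\quad(0\leq i\leq3)\qquad\text{and}\qquad x_0^{\pm1}x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}.
\end{equation}
Since $G$ is adjoint, $T=\tilde T/Z$ with $Z=\{(e_i)\in\{\pm1\}^4\mid e_0e_1e_2e_3=1\}$.
We regard $\tilde T$ as the diagonal torus of $\tilde H$, where
\[
\tilde H:=\SL_2\times\Res_{L/k}\SL_2,\qquad H:=\tilde H/Z .
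\]
The Weyl group $W_H\subset W$ of $H$ has order $16$ and is generated by the inversions of the $x_i$.
Since $W$ is transitive on the roots, $W_H$ is the stabilizer of $\{\alpha_0^{\pm1}\}$.
The stabilizer $W_0$ of $\alpha_0$ is generated by the inversions of $x_1,x_2,x_3$.

The dual group of $G$ is $\hat G=\mathrm{Spin}_8(\CC)$.
Viewing $\alpha_0$ as a cocharacter of $\hat T$, put $s=\alpha_0(-1)$.
The centralizer of $s$ is connected because $\hat G$ is simply connected.
Its roots are the $\pm\alpha_i^\vee$, so it is $\hat H$.
In particular,
\begin{equation}\label{eq:stab}
\{\omega\in W\mid\omega s=s\}=W_H .
\end{equation}
The Galois action fixes $s$.
It also fixes the highest root group of $\hat G$ pointwise, so it preserves a pinning of $\hat H$.
Thus $s$ and the inclusion ${}^LH\subset{}^LG$ define an elliptic endoscopic datum in the sense of \cite[Section 2.1]{KS}, which we also denote by $H$.

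\begin{lemma}\label{lem:datum}
Every endoscopic datum of $G$ over $k$ is equivalent to a datum $(H',\mathcal H',s',\xi')$ in which $s'$ commutes with $\xi'(\mathcal H')$.
If, for such a datum, $s'$ is conjugate to $s$, then the datum is equivalent to $H$.
\end{lemma}
\begin{proof}
By definition, $s'$ commutes with $\xi'(\mathcal H')$ up to a cocycle in the center $Z(\hat G)$ whose class is locally trivial.
Since $[L:k]$ is odd, $Z(\hat G)$ is a direct summand of the Galois module induced from $\{\pm1\}$ over $L$.
A locally trivial quadratic character of $L$ is trivial.
Hence the cocycle is a coboundary, and we remove it by multiplying $s'$ by a central element.

If $s'$ is conjugate to $s$, we may assume $s'=s$.
Then $\xi'(\mathcal H')$ lies in the centralizer ${}^LH$ of $s$ in ${}^LG$.
It contains $\hat H$ and surjects onto the Weil group, so it equals ${}^LH$.
\end{proof}

\subsection{Stable conjugacy classes}
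Put $\fc_H=T/W_H$ and $\fc_G=T/W$.
The natural map $\fc_H\to\fc_G$ is a finite morphism over $k$.
A point of $\fc_H$ is \emph{strongly $G$-regular} if its representatives in $T$ have trivial stabilizer in $W$.
The map is \'etale at these points.
For a field $F\supset k$, a strongly $G$-regular stable class $t$ of $H(F)$ is determined by its image in $\fc_H(F)$, which we also denote by $t$.
We say that $\gamma\in G(F)$ \emph{corresponds} to $t$ if they have the same image in $\fc_G(F)$.

Let $\mu=\alpha_0+\alpha_0^{-1}+2=(x_0+x_0^{-1})^2$, which is a function on $\fc_H$ defined over $k$.
Fix $a\in k\setminus\{0,\pm2\}$.
We say that $t\in\fc_H(F)$ \emph{lies over $a$} if $\mu(t)=a^2$.
Such a point has a lift to $\tilde T(\bar F)$ with $x_0+x_0^{-1}=a$.
We then write
\[
t=t(b),\qquad b=(x_i+x_i^{-1})_{1\leq i\leq3}\in L\otimes_k\bar F .
\]
The element $b$ is unique up to an even number of sign changes.
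Thus $t$ is determined by $b^2\in L\otimes F$ and $\Nm(b)\in F$.
Since $\Nm(-1)=-1$, we can take $b\in L\otimes F$ if and only if $b^2$ is a square in $L\otimes F$.
In this case $t(b)$ is the class of the image of an element of $\tilde H(F)$ with traces $(a,b)$.

\begin{definition}\label{def:admissible}
An element $b\in L_v$ is \emph{admissible} for $a$ if $b(b^2-4)\in L_v^\times$ and $\beta(x)\neq\alpha_0(x)$ for every root $\beta\neq\alpha_0$, where $x\in\tilde T$ has traces $(a,b)$.
By (\ref{eq:roots}), the second condition means that
\begin{equation}\label{eq:admissible}
x_0^4\neq1,\qquad x_0^2\neq x_i^{\pm2}\ \ (1\leq i\leq3),\qquad x_0,\,x_0^3\neq x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:unlinked}
If $b$ is admissible for $a$, then $t(b)$ is strongly $G$-regular.
No other point of $\fc_H$ lying over $a$ has the same image in $\fc_G$.
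\end{lemma}
\begin{proof}
Let $t\in T$ be the image of $x$, and suppose that $\omega t$ lies over $a$ for some $\omega\in W$.
Then $(\omega^{-1}\alpha_0)(t)=\alpha_0(t)^{\pm1}$.
Admissibility gives $\omega^{-1}\alpha_0=\alpha_0^{\pm1}$, so $\omega\in W_H$.
This proves the second assertion.

If $\omega t=t$, the same argument gives $\omega\in W_0$.
Each $x_i$ inverted by $\omega$ then satisfies $x_i^{-1}=\pm x_i$.
This is excluded by the condition $b(b^2-4)\in L_v^\times$, so $\omega=1$.
\end{proof}

\subsection{Measures}
On each semisimple group over $k$ we fix an invariant form of top degree.
We choose these forms compatibly with isogenies, products and inner twistings.
On a maximal torus we use the form $\bigwedge_id\lambda_i/\lambda_i$, where $(\lambda_i)$ is a basis of the character lattice.
These choices define the local orbital integrals $O_\gamma(f_v)$.
The stable orbital integral at a strongly regular element is the integral over the $k_v$-points of its geometric conjugacy class.

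For an elliptic element over $k$, the product of the local integrals converges when the places are ordered by norm.
Up to a positive constant independent of the element, it is the adelic integral for the Tamagawa measures.
Constants of this kind play no role below.

\section{The trace formula and transfer}\label{sec:tf}
\subsection{Stabilization for $G$}
Let $\Delta_v(t,\gamma)$ be the transfer factors of \cite{LS} for $H$, including the discriminant term, normalized so that the product formula holds.
For $f_v\in C_c^\infty(G(k_v))$ and a strongly $G$-regular stable class $t$ of $H(k_v)$, set
\[
f_v^H(t):=\sum_\gamma\Delta_v(t,\gamma)\,O_\gamma(f_v),
\]
where $\gamma$ runs over the conjugacy classes of $G(k_v)$ corresponding to $t$.
For any other endoscopic datum $\fe$ we define $f_v^\fe$ in the same way, using a $z$-extension if necessary.

For finite $v$, the factor $\Delta_v$ is non-zero and locally constant on the set of corresponding pairs.
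If $\gamma'$ is stably conjugate to $\gamma$, then
\begin{equation}\label{eq:kappa}
\Delta_v(t,\gamma')=\Delta_v(t,\gamma)\,\langle\mathrm{inv}(\gamma,\gamma'),\kappa_t\rangle .
\end{equation}
Here, the terms are as follows:
\begin{itemize}
\item $\mathrm{inv}(\gamma,\gamma')\in H^1(k_v,G_\gamma)$ is the usual invariant, where $G_\gamma$ is the centralizer of $\gamma$.
\item $\kappa_t\in\hat G_\gamma$ is the image of $s$ under the identification $G_\gamma\cong T$ over $\bar k_v$ which carries $\gamma$ to a representative of $t$.
\item $\langle\ ,\ \rangle$ is the Tate--Nakayama pairing, with the appropriate sign convention.
\end{itemize}
The same formula holds, with $s'$ in place of $s$, for any datum normalized as in Lemma \ref{lem:datum}.

Let $R_G$ be the regular representation on $L^2(G(k)\backslash G(\A))$.
The quotient is compact.

\begin{theorem}\label{thm:stab}
\begin{enumerate}
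\item \textup{(Stabilization; \cite{Lan}, \cite[Theorem 6.4.C]{KS})}
Let $f=\otimes_vf_v\in C_c^\infty(G(\A))$, with $f_u$ supported on strongly regular elements.
Then
\[
\tr R_G(f)=\sum_\fe c(\fe)\sum_t\prod_vf_v^\fe(t).
\]
Here $\fe$ runs over the equivalence classes of elliptic endoscopic data and $c(\fe)>0$.
The inner sum is over the elliptic, strongly $G$-regular stable classes of $k$-points of the endoscopic group.
\item \textup{(Fundamental lemma; \cite{Ngo}, \cite{Wal06}, \cite{Wal08})}
For all $v$ outside a finite set, the function $(1_{G(\cO_v)})^H$ equals $\mathrm{vol}\,G(\cO_v)/\mathrm{vol}\,H(\cO_v)$ times the stable orbital integral of $1_{H(\cO_v)}$.
\end{enumerate}
\end{theorem}

\subsection{The trace formula for a quaternion algebra}
Let $B$ be the quaternion algebra over $L$ which is ramified at all real places and split at all finite places other than $u$.
Its behavior at $u$ is determined by parity.
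Put
\[
Q:=\Res_{L/k}\SL_1(B).
\]
The quotient $Q(k)\backslash Q(\A)$ is compact, and $Q(k_\infty)$ is a product of $\SL_2(\CC)$ and copies of $\SU(2)$.
Let $R_Q$ be the regular representation and let $m(\pi)$ be the multiplicity of $\pi$ in it.
Using a maximal order, we identify $Q(k_v)$ with $\SL_2(L_v)$ for finite $v\neq u$.

For $\phi_v\in C_c^\infty(Q(k_v))$ and $b\in L_v$ with $b^2-4\in L_v^\times$, let $\phi_v^\natural(b)$ be the stable orbital integral of $\phi_v$ over the elements of reduced trace $b$.
It is zero if there is no such element.
We call $b$ \emph{elliptic} if $b^2-4$ is a non-square in every factor of $L_v$.

\begin{lemma}\label{lem:tfQ}
Let $\phi=\otimes_v\phi_v\in C_c^\infty(Q(\A))$.
Suppose that $\phi_u$ is supported on regular elliptic elements and that its orbital integrals are constant on stable classes.
Then, up to a positive constant independent of $\phi$,
\[
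\tr R_Q(\phi)=\sum_{b\in L\setminus\{\pm2\}}\ \prod_v\phi_v^\natural(b).
\]
\end{lemma}
\begin{proof}
If the product is non-zero, then $L[X]/(X^2-bX+1)$ embeds in $B$ locally, hence globally.
So $b$ is the trace of an element of $Q(k)$.
By pre-stabilization (\cite{LL}, \cite[Section 9]{Kot}), its stable class contributes the sum of a stable orbital integral and one $\kappa$-orbital integral.
Since $b$ is elliptic at $u$, the character $\kappa$ takes opposite values on the two conjugacy classes of trace $b$ in $Q(k_u)$.
Hence the $\kappa$-orbital integral vanishes.
The classes which are not regular elliptic at $u$ contribute nothing.
\end{proof}

\subsection{Transfer at the finite places}
\begin{definition}\label{def:match}
We say that $f_v\in C_c^\infty(G(k_v))$ \emph{matches $\phi_v$ over $a$} if, for every strongly $G$-regular class $t$ lying over $a$,
\[
f_v^H(t)=
\begin{cases}
\phi_v^\natural(b)&\text{if $t=t(b)$ with $b\in L_v$};\\
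0&\text{otherwise}.
\end{cases}
\]
\end{definition}

We use the following standard fact about a reductive $p$-adic group.
Consider a locally constant class function on the strongly regular set whose support is compact modulo conjugation.
It is the orbital integral of a test function supported on strongly regular elements.
Indeed, the map from the strongly regular set to its space of conjugacy classes is a submersion.

\begin{lemma}\label{lem:finite}
Let $v$ be finite.
Suppose that $\phi_v^\natural$ is locally constant, compactly supported and invariant under $\mu_2(L_v)$.
Suppose that every $b$ in its support is admissible for $a$, and that $t(b)$ corresponds to an element of $G(k_v)$.
\begin{enumerate}
\item Some $f_v$ supported on strongly regular elements matches $\phi_v$ over $a$.
\item Suppose that $v=u$ and that these classes $t(b)$ are elliptic.
Let $\mathcal N\subset k_u$ be a neighborhood of $a^2$.
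Then we can also arrange that $f_u^H(t)=0$ whenever $\mu(t)\notin\mathcal N$, and that $f_u^\fe=0$ for every endoscopic datum $\fe$ over $k$ which is not equivalent to $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\Sigma\subset\fc_H(k_v)$ be the closed set of points lying over $a$, and put $C=\{t(b)\mid\phi_v^\natural(b)\neq0\}$.
The set $C$ is compact.
It is open in $\Sigma$, because squaring is a local homeomorphism of $L_v^\times$.
By the invariance under $\mu_2(L_v)$, the function $\phi_v^\natural$ descends to $C$.

The map $\fc_H(k_v)\to\fc_G(k_v)$ is proper, so the image of $\Sigma\setminus C$ is closed.
By Lemma \ref{lem:unlinked}, it is disjoint from the image of $C$.
The same lemma shows that the map is injective on $C$ and a local homeomorphism near $C$.
Hence $C$ has a compact open neighborhood $U\subset\fc_H(k_v)$ with the following properties:
\begin{itemize}
\item $U$ consists of strongly $G$-regular classes and maps injectively to $\fc_G(k_v)$;
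\item the image of $U$ does not meet the image of $\Sigma\setminus C$.
\end{itemize}
Extend $\phi_v^\natural$ to a locally constant function $\Psi$ on $U$.
Let $n(\gamma)$ be the number of conjugacy classes in the stable class of $\gamma$.
Choose $f_v$ such that
\begin{equation}\label{eq:choice}
O_\gamma(f_v)=\frac{\Psi(t)}{n(\gamma)\,\Delta_v(t,\gamma)}\quad\text{if $\gamma$ corresponds to $t\in U$},
\end{equation}
and such that all other orbital integrals vanish.
Then $f_v^H=\Psi$ on $C$ and $f_v^H=0$ on $\Sigma\setminus C$.

(2) Shrink $U$ so that it consists of elliptic classes and $\mu(U)\subset\mathcal N$.
Since $u$ is inert in $L$, the local Galois group fixes no non-trivial element of $Z(\hat G)$.
Hence $H^1(k_u,G)$ is trivial by \cite[Theorem 1.2]{Kot}.
So, if $\gamma$ corresponds to $t\in U$, the conjugacy classes in its stable class are parametrized by the whole group $H^1(k_u,G_\gamma)$.
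As $G_\gamma$ is anisotropic, the dual of this group is the group of Galois-fixed points of $\hat G_\gamma$.

By (\ref{eq:kappa}), (\ref{eq:choice}) and the orthogonality of characters, the $\kappa$-orbital integral of $f_u$ at $\gamma$ vanishes unless $\kappa=\kappa_t$.
If $f_u^\fe\neq0$, then the element $s'$ of $\fe$ is therefore conjugate to $s$, and $\fe$ is equivalent to $H$ by Lemma \ref{lem:datum}.
If $f_u^H(t')\neq0$, then on representatives in $T$ we have $t'=\omega t$, with $t\in U$ and $\kappa_{t'}=\kappa_t$.
Thus $\omega$ fixes $s$.
By (\ref{eq:stab}), the class $t'$ equals $t$, and so $\mu(t')\in\mathcal N$.
\end{proof}

\begin{lemma}\label{lem:unramified}
Let $v\nmid2$ be unramified in $L$ and satisfy Theorem \ref{thm:stab}.(2), and suppose that $a\in\cO_v$.
Put $f_v=1_{G(\cO_v)}$ and $\phi_v=1_{Q(\cO_v)}$.
Let $t(b)$ be a strongly $G$-regular class of $H(k_v)$ lying over $a$.
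\begin{enumerate}
\item If $f_v^H(t(b))\neq0$, then $b\in L\otimes k_v^{\mathrm{ur}}$.
\item If $b\in L_v$, then $f_v^H(t(b))=c_v(a)\,\phi_v^\natural(b)$, where $c_v(a)>0$ does not depend on $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
The isogeny $\tilde H\to H$ is finite \'etale over $\cO_v$.
Hence an element of $H(\cO_v)$ lifts to $\tilde H(k_v^{\mathrm{ur}})$, and (1) follows from the fundamental lemma.

In case (2), strong regularity implies that the isogeny maps the geometric conjugacy class with traces $(a,b)$ isomorphically onto that of $t(b)$.
A point of $\tilde H(k_v)$ is integral if and only if its image is integral.
So the stable orbital integral of $1_{H(\cO_v)}$ is the product of $\phi_v^\natural(b)$ and the stable orbital integral of $1_{\SL_2(\cO_v)}$ at trace $a$.
The latter is positive, because the companion matrix is integral.
\end{proof}

\subsection{Transfer at the infinite places}
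Fix a function $h$ with $h(0)=1$ such that $r\mapsto h(r^2)$ is the Fourier transform of an even function in $C_c^\infty(\R)$.
For $X\geq1$, put $h_X(\lambda)=h(X\lambda)$.

Let $j\in\{2,3\}$ and let $\square_j$ be the Hodge Laplacian on $j$-forms.
By the finite propagation speed of the wave equation, $h_X(\square_j)$ acts on $\HH^7$ as convolution with a smooth compactly supported function $G(k_{v_0})\to\mathrm{End}(\Lambda^j\CC^7)$.
Let $f_{v_0}$ be the trace of this function.
At the other infinite places let $f_v$ be the constant function of integral $1$.
Denote the product by $f_{\infty,X}$.

As in \cite{BM}, the trace $\tr R_G(f_{\infty,X}\otimes f_\fin)$ equals the trace of $h_X(\square_j)\circ f_\fin$ on the $j$-forms of $Y_K$, for $K$ small enough.
By Weyl's law and dominated convergence,
\begin{equation}\label{eq:hodge}
\lim_{X\to\infty}\tr R_G(f_{\infty,X}\otimes f_\fin)=\tr(f_\fin\mid V^j).
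\end{equation}

Let $J(d,r)$, for $d\in\frac12\Z$ and $r\in\CC$, be the principal series of $\SL_2(\CC)$ obtained by normalized induction from the character $e^{(\ell+i\theta)/2}\mapsto e^{id\theta+ir\ell}$.
Consider the irreducible representations of $Q(k_\infty)$ which have dimension at most $5$ at each real place.
Let $\cF_2$ consist of those which are trivial at $w_0$.
Let $\cF_3$ consist of those whose component at $w_0$ is trivial or equal to $J(d,0)$ with $d\in\{1,2,3\}$.
Both sets are finite.
Define $\Pi_j\in\cF_j$ as follows:
\[
\left\{
\begin{array}{l}
\Pi_2\text{ is the trivial representation};\\
\Pi_3\text{ is $J(1,0)$ at $w_0$ and is trivial at the real places}.
\end{array}
\right.
\]

\begin{lemma}\label{lem:infinite}
Suppose that $|a|_v<2$ for all infinite $v$, and that the roots of $X^2-aX+1$ are not roots of unity.
There are functions $\phi_{\infty,X}\in C_c^\infty(Q(k_\infty))$ and $e_j:\cF_j\to\CC$ with the following properties.
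\begin{enumerate}
\item $f_{\infty,X}^H(t(b))=\phi_{\infty,X}^\natural(b)$ for all $b\in L\otimes k_\infty$ such that $t(b)$ is strongly $G$-regular.
\item For every $\phi_\fin\in C_c^\infty(Q(\A_\fin))$,
\[
\lim_{X\to\infty}\tr R_Q(\phi_{\infty,X}\otimes\phi_\fin)=\sum_{\pi_\infty\in\cF_j}m(\pi)\,e_j(\pi_\infty)\tr\pi_\fin(\phi_\fin).
\]
\item $e_j(\Pi_j)\neq0$.
\end{enumerate}
\end{lemma}\noindent
Lemma \ref{lem:infinite} is proved in Appendix \ref{app}.

\section{Test functions on the quaternionic group}\label{sec:test}
\subsection{An automorphic representation}
For $j=2$, let $\sigma$ be the trivial representation of $B^\times(\A_L)$ and let $\eta$ be the trivial character of $k_\fp^\times$.
For $j=3$, we take $\sigma$ and $\eta$ from the next lemma.
The construction is the one used in \cite{LSch} and \cite{Clo}, with additional local conditions.

\begin{lemma}\label{lem:cm}
There is an infinite-dimensional automorphic representation $\sigma$ of $B^\times(\A_L)$, with trivial central character, such that:
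\begin{enumerate}
\item $\sigma_\infty$ restricts to $\Pi_3$;
\item for $w$ above $S_1$, the component $\sigma_w$ is, or corresponds to, a supercuspidal representation of $\GL_2(L_w)$;
\item for $w\mid\fp$, the restriction of $\sigma_w$ to $\SL_2(k_\fp)$ is induced from a unitary character $\eta$ of $k_\fp^\times$, independent of $w$, such that $\eta^8$ is ramified;
\item the unramified components of $\sigma$ are tempered.
\end{enumerate}
\end{lemma}
\begin{proof}
A $p$-adic field has at least three quadratic extensions, and at most one factor of $L_v$ is quadratic over $k_v$.
So there is a totally imaginary quadratic extension $E/k$, split at $\fp$, such that $E\otimes_kL_w$ is a field for all $w$ above $S_1$.
Let $\varepsilon$ be its quadratic character.

The unitary Hecke characters $\chi$ of $E$ which restrict to $\varepsilon$ on $\A^\times$ form a torsor under the dual of the compact group $E^\times\A^\times\backslash\A_E^\times$.
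The compact group
\[
(\cO_E\otimes\cO_\fp)^\times/\cO_\fp^\times\ \times\prod_{v\mid\infty\text{ or }v\in S_1}E_v^\times/k_v^\times
\]
embeds in this quotient, so all of its characters extend.
We can therefore choose $\chi$ such that:
\begin{itemize}
\item $\chi_v(z)=z/|z|$ for $v\mid\infty$;
\item $z\mapsto\chi_v(z/\bar z)^6$ is non-trivial for $v\in S_1$;
\item $\chi_\fp=(\chi',\chi'^{-1})$, where $\chi'^{16}$ is ramified.
\end{itemize}

Consider the automorphic induction of $\chi\circ\Nm_{EL/E}$ to $\GL_2(\A_L)$ (see \cite[Section 12]{JL}).
It is tempered, and its central character is $(\varepsilon\circ\Nm_{L/k})^2=1$.
Above $S_1$, the local norm groups of $EL/E$ contain the sixth powers.
So the inducing character differs from its conjugate, and the representation is supercuspidal there.
At the real places it is the discrete series of weight $2$.
At $w_0$ it is induced from $(z/|z|,\bar z/|z|)$, and so it restricts to $J(1,0)$.
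Its Jacquet--Langlands transfer $\sigma$ to $B^\times$ has the required properties, with $\eta=\chi'^2$.
\end{proof}

\subsection{Functions with regular support}
Fix a finite set $S_0\supset S_1\cup\{\fp\}$ of finite places.
We require that it contain the places dividing $2$, the places at which $L$ or $\sigma$ ramifies, and the exceptions in Theorem \ref{thm:stab}.(2).
We also require that the primes of $L$ above $S_0$ generate the narrow class group of $L$.

We want to isolate $\sigma$ by test functions to which Lemma \ref{lem:finite} applies.
For this we use functions of Iwahori level with regular support, an idea due to Flicker \cite{Fli}.

\begin{proposition}\label{prop:test}
Let $j\in\{2,3\}$.
There are a finite set $S\supset S_0$ of finite places and a function $\phi_\fin=\otimes_v\phi_v$, with $\phi_v=1_{Q(\cO_v)}$ for $v\notin S$, such that:
\begin{enumerate}
\item For $v\in S$, the traces $b$ of the elements in the support of $\phi_v$ satisfy $b(b^2-4)\in L_v^\times$.
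The function $\phi_v$ is invariant under $\mu_2(L_v)$, and its orbital integrals are constant on stable classes.
\item For $v\in S_1$, these traces are elliptic and satisfy $x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}\neq1$.
\item $\phi_\fp^\natural(b)=\eta(x_1x_2x_3)^{-1}$ if $b=(x_i+x_i^{-1})_i$ with $x_i\in k_\fp$ and $|x_i|_\fp=q$ for all $i$.
For all other $b$ we have $\phi_\fp^\natural(b)=0$.
\item There is $c\neq0$ such that, for every function $e:\cF_j\to\CC$,
\[
\sum_{\pi_\infty\in\cF_j}m(\pi)\,e(\pi_\infty)\tr\pi_\fin(\phi_\fin)=c\,e(\Pi_j).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
To \emph{symmetrize} $\phi_v$ means to average its translates by $\mu_2(L_v)$ and its conjugates by representatives of the finite group $B_v^\times/L_v^\times Q(k_v)$.
This does not change $\tr\sigma_v(\phi_v)$, and it makes the orbital integrals constant on stable classes.
The restriction of $\sigma_v$ to $Q(k_v)$ is a finite sum of irreducible representations, all conjugate under $B_v^\times$.
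A symmetrized function has the same trace on all of them.

\emph{Step 1: the places in $S_0$.}
The character of $\sigma_v$ is locally constant and not identically zero on the regular set of $Q(k_v)$.
For $v\in S_1$ it is non-zero at the regular elliptic elements near $1$.
For $j=3$, this follows from the Jacquet--Langlands character identity, which expresses it up to sign as the character of a finite-dimensional representation.
The inequalities $b(b^2-4)\in L_v^\times$ and $(x_1^{\pm1}x_2^{\pm1}x_3^{\pm1})^2\neq1$ hold on a dense open set.
For $v\in S_0\setminus\{\fp\}$, we symmetrize the characteristic function of a small neighborhood of a suitable point.
We obtain $\phi_v$ satisfying (1), (2) and $\tr\sigma_v(\phi_v)\neq0$.

At $\fp$, we take a function with the orbital integrals in (3) and symmetrize it.
This preserves (3), since $\eta(-1)=1$.
For $j=2$, its integral is positive.
For $j=3$, the trace $\tr\sigma_\fp(\phi_\fp)$ is a non-zero multiple of the cube of
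\[
\int_{|x|_\fp=q}\big(\eta(x)+\eta(x)^{-1}\big)\eta(x)^{-1}\,d^\times x,
\]
which is non-zero because $\eta^2$ is ramified.

If $j=2$, take $S=S_0$.
By strong approximation, an automorphic representation of $Q(\A)$ which is trivial at $w_0$ is trivial.
This proves (4).
From now on let $j=3$.

\emph{Step 2: a finite set of Satake parameters.}
Choose a compact open subgroup $K_0\subset\prod_{v\in S_0}Q(k_v)$ under which $\otimes_{v\in S_0}\phi_v$ is bi-invariant.
Put $K=K_0\prod_{v\notin S_0}Q(\cO_v)$.
Consider the automorphic representations $\pi$ with $\pi_\infty\in\cF_3$ which have a non-zero vector fixed by $gKg^{-1}$ for some $g\in B^\times(\A_{L,\fin})$.
At each $w$ not above $S_0$, a $\GL_2(L_w)$-conjugate of $\pi_w$ is spherical, with a Satake parameter $\{z_w^{\pm1}\}$.
Let $\mathcal E$ be the set of the resulting families $(z_w^{\pm1})_w$.

The set $\mathcal E$ is finite.
Indeed, $K$ is normalized by a compact open subgroup $\tilde K$ of $B^\times(\A_{L,\fin})$, and $B^\times\backslash B^\times(\A_{L,\fin})/\tilde K$ is finite.
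Conjugation by $B^\times$ preserves automorphy, the class of $\pi_\infty$, and the family.
So we may take $g$ in a finite set.
For each $g$ there are finitely many $\pi$, since $Q(k)\backslash Q(\A)$ is compact.

Let $(\zeta_w^{\pm1})_w$ be the family of $\sigma$, so that $|\zeta_w|=1$.
Choose a finite set $S\supset S_0$ such that every other family in $\mathcal E$ differs from it at some place above $S\setminus S_0$.

\emph{Step 3: the places in $S\setminus S_0$.}
Let $w$ lie above $S\setminus S_0$, with uniformizer $\varpi$ and residue cardinality $q_w$.
Let $I\subset\SL_2(L_w)$ be the standard Iwahori subgroup.
Put $\delta=\mathrm{diag}(\varpi,\varpi^{-1})$ and $\mathsf U_w=1_{I\delta I}/\mathrm{vol}(I)$.
Then $\mathsf U_w^m$ is supported on $I\delta^mI$, whose elements have trace of valuation $-m$ when $m\geq1$.

The $I$-fixed vectors of an irreducible representation map isomorphically onto the unramified part of its Jacquet module.
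Consequently, $q_wz$ is an eigenvalue of $\mathsf U_w$ on these vectors only if the representation is a subquotient of the unramified principal series with parameter $z$.
On that principal series, the two eigenvalues are $q_wz^{\pm1}$.

Let $\phi_w$ be the symmetrization of $\Phi_w(\mathsf U_w)$, where $\Phi_w$ is a polynomial with $\Phi_w(0)=0$.
Then (1) holds.
The level of $\phi_\fin$ does not depend on the $\Phi_w$.
Hence only a fixed finite set of representations $\pi$ can contribute to (4).
The conjugates of their components $\pi_w$ give finitely many eigenvalues of $\mathsf U_w$.
Choose $\Phi_w$ equal to $1$ at $q_w\zeta_w^{\pm1}$ and to $0$ at the other eigenvalues.
Then $\tr\sigma_w(\phi_w)=2$.

\emph{Step 4: proof of (4).}
Suppose that $\pi$ is automorphic, $\pi_\infty\in\cF_3$ and $\tr\pi_\fin(\phi_\fin)\neq0$.
By Step 3, $\pi_w$ is a constituent of $\sigma_w$ for all $w$ above $S\setminus S_0$.
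Thus $\pi$ defines a family in $\mathcal E$, and by the choice of $S$ it is the family of $\sigma$.
In particular $\pi$ is not trivial.

The representation $\pi$ occurs in the restriction of an automorphic representation $\sigma'$ of $B^\times(\A_L)$ (see \cite{LL}, \cite[Chapter 4]{HS}).
Two cuspidal representations of $\GL_2(\A_L)$ whose adjoint lifts agree at almost all places are twists of each other by \cite[Theorem 4.1.2]{Ram}.
By the Jacquet--Langlands correspondence, $\sigma'$ is a twist of $\sigma$.
So $\pi_w$ is a constituent of $\sigma_w$ at every place.
It follows that $\pi_\infty=\Pi_3$.
Since the $\phi_v$ with $v\in S$ are symmetrized, all these $\pi$ have the same trace $\tr\pi_\fin(\phi_\fin)$.

It remains to find one such $\pi$.
Take a non-zero automorphic form in $\sigma$ fixed by $\tilde K^S=\prod_{w\nmid S}\GL_2(\cO_{L_w})$.
The norm theorem for $B$ and the condition on the narrow class group give
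\[
B^\times(\A_L)=B^\times\cdot Q(\A)\cdot B_\infty^\times B_S^\times\cdot\tilde K^S .
\]
Hence a translate of the form by $B_\infty^\times B_S^\times$ has non-zero restriction to $Q(\A)$.
This yields an automorphic constituent $\pi$ of $\sigma$ which is spherical outside $S$.
By Steps 1 and 3, $\tr\pi_\fin(\phi_\fin)\neq0$.
\end{proof}

\section{Main Result}\label{sec:main}
Fix $j\in\{2,3\}$, and let $S$ and $\phi_\fin$ be as in Proposition \ref{prop:test}.
We first choose $a$.

\begin{lemma}\label{lem:a}
There is $a\in k$, integral outside $S$ and with $|a|_\fp>q^3$, for which the hypotheses of Lemma \ref{lem:infinite}, of Lemma \ref{lem:finite}.(1) for all $v\in S$, and of Lemma \ref{lem:finite}.(2) are satisfied.
\end{lemma}
\begin{proof}
Choose a totally imaginary quadratic extension $E'/k$ which is non-split at $S_1$ and split at $S\setminus S_1$.
Select one prime of $E'$ above each place of $S\setminus S_1$, and let $y$ generate a positive power of their product.
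Put $x_0=(y/\bar y)^{m!}$ and $a=x_0+x_0^{-1}$.
Then $a$ is integral outside $S$.
Since $\fp\in S\setminus S_1$, the number $x_0$ is not a root of unity.
It has absolute value $1$ at the infinite places, so $|a|_v<2$ there.

Let $m\to\infty$.
For $v\in S\setminus S_1$, the valuation of $x_0$ at a place above $v$ tends to $\pm\infty$.
For $v\in S_1$, the element $x_0$ tends to $1$ in the profinite group of elements of norm one in $E'_v$.
The supports of the $\phi_v^\natural$ are compact.
By Proposition \ref{prop:test}.(1) and (2), the inequalities (\ref{eq:admissible}) therefore hold on these supports for large $m$.

For $v\in S_1$ the classes $t(b)$ are elliptic, and elliptic maximal tori transfer to every inner form \cite[Section 10]{Kot}.
For the other $v\in S$, the group $G$ is quasi-split, so every class of $H(k_v)$ corresponds to an element of $G(k_v)$ \cite[Section 1.3]{LS}.
\end{proof}

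For $v\notin S$, put $f_v=1_{G(\cO_v)}$.
For $v\in S\setminus\{u\}$, let $f_v$ be any function matching $\phi_v$ over $a$.
Such functions exist by Lemma \ref{lem:finite}.(1).

It remains to choose $f_u$.
For each $v\neq u$ there is a compact set $\mathcal N_v\subset k_v$ such that $f_v^H(t)\neq0$ implies $\mu(t)\in\mathcal N_v$:
\begin{itemize}
\item For $v\in S$, this follows from the properness of $\fc_H(k_v)\to\fc_G(k_v)$.
\item For finite $v\notin S$, we take $\mathcal N_v=\cO_v$, by the fundamental lemma.
\item For infinite $v$, we take $\mathcal N_v=[0,4]$, for all $X$.
Indeed, the maximal tori of $G(k_v)$ have split rank $1$ if $v=v_0$ and $0$ otherwise.
So only the maximally compact tori of $H(k_v)$ occur in $G(k_v)$, and $|\alpha_0|=1$ on them.
\end{itemize}
Since $k$ is discrete in $\A$, there is a compact neighborhood $\mathcal N_u$ of $a^2$ in $k_u$ such that
\begin{equation}\label{eq:onevalue}
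k\cap\prod_v\mathcal N_v\subset\{a^2\}.
\end{equation}
Let $f_u$ be given by Lemma \ref{lem:finite}.(2) for this neighborhood, and put $f_\fin=\otimes_{v\nmid\infty}f_v$.

\begin{theorem}\label{thm:main}
We have $\tr(f_\fin\mid V^j)\neq0$.
Consequently, for every arithmetic subgroup $\Gamma\subset G(k)$, there is an ideal $\fa$ such that $b_i(\Gamma(\fa))>0$ for $i=2,3,4,5$.
\end{theorem}
\begin{proof}
Put $f=f_{\infty,X}\otimes f_\fin$.
By Theorem \ref{thm:stab}.(1) and Lemma \ref{lem:finite}.(2),
\begin{equation}\label{eq:onlyH}
\tr R_G(f)=c(H)\sum_t\prod_vf_v^H(t).
\end{equation}
Consider a class $t$ with a non-zero term.
By (\ref{eq:onevalue}), it lies over $a$.
Write $t=t(b)$, so that $b^2\in L$.
By Definition \ref{def:match}, $b^2$ is a non-zero square at every place above $S$.
By Lemma \ref{lem:unramified}.(1), adjoining its square root to $L$ gives an extension which is unramified at all other finite places.
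Since the primes above $S$ generate the narrow class group, this extension is trivial.
Thus we may take $b\in L$.
This $b$ is unique, because $\Nm(-b)=-\Nm(b)$.

Conversely, if $b\in L$ and $\phi_u^\natural(b)\neq0$, then $t(b)$ is elliptic and strongly $G$-regular.
So it occurs in (\ref{eq:onlyH}).
Definition \ref{def:match}, Lemma \ref{lem:unramified}.(2) and Lemma \ref{lem:infinite}.(1) now give
\[
\tr R_G(f)=c(H)\prod_{\substack{v\notin S\\ v\nmid\infty}}c_v(a)\ \sum_{b}\phi_{\infty,X}^\natural(b)\prod_{v\nmid\infty}\phi_v^\natural(b).
\]
The product of the $c_v(a)$ converges to a positive number.
Indeed, up to an absolutely convergent product of volumes, it is the part outside $S$ of an elliptic stable orbital integral on $\SL_2$.
By Lemma \ref{lem:tfQ}, there is therefore a constant $C\neq0$, independent of $X$, such that
\begin{equation}\label{eq:comparison}
\tr R_G(f_{\infty,X}\otimes f_\fin)=C\,\tr R_Q(\phi_{\infty,X}\otimes\phi_\fin).
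\end{equation}
Let $X\to\infty$.
By (\ref{eq:hodge}), Lemma \ref{lem:infinite} and Proposition \ref{prop:test}.(4),
\[
\tr(f_\fin\mid V^j)=C\,c\,e_j(\Pi_j)\neq0 .
\]

Thus, for $j=2$ and for $j=3$, a connected component of some $Y_K$ has $b_j>0$.
Each component is the quotient of $\HH^7$ by a congruence subgroup of $G(k)$.
For a suitable $\fa$, the group $\Gamma(\fa)$ is torsion-free and lies in both of these subgroups.
Betti numbers do not decrease in finite covers, so $b_2(\Gamma(\fa))$ and $b_3(\Gamma(\fa))$ are positive.
Poincar\'e duality gives the degrees $4$ and $5$.
\end{proof}

\section{Application: growth in congruence towers}\label{sec:growth}
\begin{theorem}\label{thm:growth}
Let $\Gamma\subset G(k)$ be an arithmetic subgroup, and put $\nu_2=10$ and $\nu_3=13$.
There are an ideal $\fa$ and a constant $c>0$ such that, for $j=2,3$ and all large $n$,
\[
b_j(\Gamma(\fa\fp^n))\geq c\,[\Gamma:\Gamma(\fa\fp^n)]^{\nu_j/28}.
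\]
\end{theorem}

We keep the notation of Section \ref{sec:main}.
The groups $G$, $H$ and $T$ split over $k_\fp$, and we regard $T$ as a torus of both $G$ and $H$.
Let $K_n$ be the kernel of $G(\cO_\fp)\to G(\cO_\fp/\fp^n)$ for the split model.

\subsection{A family of matching functions}
Let $\epsilon\in k_\fp$ be the root of $X^2-aX+1$ with $|\epsilon|_\fp=|a|_\fp>q^3$.
Consider the following coset of $\tilde T(\cO_\fp)$:
\[
\Omega=\{x\in\tilde T(k_\fp)\mid|x_0|_\fp=|\epsilon|_\fp,\ |x_1|_\fp=|x_2|_\fp=|x_3|_\fp=q\}.
\]
By (\ref{eq:roots}), no root has absolute value $1$ on $\Omega$, and $\alpha_0$ is the only root of maximal absolute value.
So the image $\bar\Omega\subset T(k_\fp)$ consists of strongly regular elements and is disjoint from its non-trivial $W$-translates.

A stable class meeting $T(k_\fp)$ is a single conjugacy class.
On a split torus we may use trivial $\chi$-data in \cite[Section 3]{LS}.
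Then $\Delta_\fp(t,t)$ is the product of a constant, a quasi-character $\vartheta(t)$ and the discriminant term.
The last factor is constant on $\bar\Omega$.
Since $t^{-1}$ is conjugate to $t$ in both $G$ and $H$, we have $\vartheta^2=1$.

Let $\psi$ be a character of $\cO_\fp^\times$ with $\psi(-1)=1$.
The function
\[
\Psi_\psi(x)=\psi(x_0/\epsilon)^{-1}\eta(x_1x_2x_3)^{-1}
\]
descends to $\bar\Omega$.
Choose $f_{\fp,\psi}$, supported on the conjugates of $\bar\Omega$, such that
\[
O_t(f_{\fp,\psi})=\Delta_\fp(t,t)^{-1}\Psi_\psi(t)\quad\text{for }t\in\bar\Omega .
\]

This function matches $\phi_\fp$ over $a$.
Indeed, suppose that $\omega t$ lies over $a$, with $t\in\bar\Omega$ and $\omega\in W$.
Comparing absolute values gives $\omega\in W_H$, and then $t$ has a lift in $\Omega$ with $x_0=\epsilon$.
On such lifts, $\Psi_\psi$ agrees with $\phi_\fp^\natural$ by Proposition \ref{prop:test}.(3).

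The set $\mathcal N_\fp$ can be chosen independently of $\psi$.
Hence we can use the same functions $f_v$, $v\neq\fp$, for all $\psi$.
Let $K^\fp$ be a compact open subgroup under which their product is bi-invariant.
By Theorem \ref{thm:main}, for each $\psi$ the $G(k_\fp)$-module $(V^j)^{K^\fp}$ has an irreducible summand $\rho_\psi$ with $\tr\rho_\psi(f_{\fp,\psi})\neq0$.

\subsection{Computation}
\begin{lemma}\label{lem:dimension}
At most $192$ characters $\psi$ give isomorphic representations $\rho_\psi$.
There is a finite set of characters such that, if $\psi$ lies outside it and both $\psi$ and $\eta$ are trivial on $1+\fp^n$, then
\[
\dim\rho_\psi^{K_n}\geq q^{(\nu_j-1)n}.
\]
\end{lemma}
\begin{proof}
By Casselman's theorem \cite{Cas}, the character of $\rho_\psi$ on $\bar\Omega$ is the character of its Jacquet module for a suitable Borel subgroup.
The Weyl integration formula then shows that this module contains a character $\xi$ of $T(k_\fp)$ such that
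\[
\xi(x)=\vartheta(x)\,\psi(x_0)\,\eta(x_1x_2x_3)\quad\text{for }x\in\tilde T(\cO_\fp).
\]
The Jacquet module has dimension at most $|W|=192$.
This proves the first assertion.

If $\beta$ is not a root of $H$, then $2\beta^\vee=\sum_{i=0}^3\pm\alpha_i^\vee$.
Hence, on $\cO_\fp^\times$, we have
\[
\xi^4\circ\alpha_0^\vee=\psi^4,\qquad
\xi^4\circ\alpha_i^\vee=\eta^4\ \ (i=1,2,3),\qquad
\xi^4\circ\beta^\vee\in\{\psi^{\pm2}\eta^{\pm2},\psi^{\pm2}\eta^{\pm6}\}.
\]
For all but finitely many $\psi$, the only coroot giving $\psi^4$ is $\alpha_0^\vee$.
The stabilizer of $\xi|_{T(\cO_\fp)}$ in $W$ is then contained in $W_0$.
If $j=3$, it is trivial, because $\eta^4\neq\eta^{-4}$ on $\cO_\fp^\times$.

For $j=2$, let $P$ be the standard parabolic subgroup whose Levi factor $M$ has simple roots $\alpha_1,\alpha_2,\alpha_3$.
For $j=3$, let $P$ be the Borel subgroup and let $M=T$.
Then $\dim G/P=\nu_j-1$, and the stabilizer of $\xi|_{T(\cO_\fp)}$ lies in the Weyl group of $M$.
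Under this condition, parabolic induction is an equivalence between the Bernstein blocks of $M$ and $G$ defined by $\xi$ \cite{Roc}.
So $\rho_\psi=\Ind_P^G\tau$ for some $\tau$, and
\[
\dim\rho_\psi^{K_n}=|(G/P)(\cO_\fp/\fp^n)|\cdot\dim\tau^{M\cap K_n}.
\]
The first factor is at least $q^{n\dim G/P}$.

Since $\fp\nmid2$, the isogeny $\tilde T\to T$ is bijective on the subgroups of level $\fp^n$, and $\vartheta$ is trivial on them.
So $\xi$ is trivial on $T\cap K_n$.
By Jacquet's lemma, $\rho_\psi^{K_n}$ surjects onto the $(T\cap K_n)$-fixed part of the Jacquet module.
Hence it is non-zero, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
There are $(q-1)q^{n-1}/2$ characters $\psi$ which are trivial on $\pm(1+\fp^n)$.
By Lemma \ref{lem:dimension}, there is $c_1>0$ such that, for large $n$,
\[
\dim H^j(Y_{K^\fp K_n},\CC)\geq c_1q^{\nu_jn}.
\]
The image of the simply connected cover in $G(k_\fp)$ is a normal subgroup whose index is a power of $2$.
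Since $\fp\nmid2$, it contains $K_1$.
By strong approximation for this cover, the double cosets in $G(k)\backslash G(\A_\fin)/K^\fp K_n$ do not depend on $n\geq1$.
Let $g_1,\dots,g_r$ represent them.
For each large $n$, one of the groups $G(k)\cap g_iK^\fp K_ng_i^{-1}$ then has $b_j\geq c_1q^{\nu_jn}/r$.

For a suitable ideal $\fa$, possibly divisible by $\fp$, all of these groups contain $\Gamma(\fa\fp^n)$, for every $n$ and for both values of $j$.
Thus $b_j(\Gamma(\fa\fp^n))\geq c_1q^{\nu_jn}/r$.
Finally, $[\Gamma:\Gamma(\fa\fp^n)]=O(q^{28n})$ because $\dim G=28$.
\end{proof}

\appendix
\section{Computations at the infinite places}\label{app}
In this appendix we prove Lemma \ref{lem:infinite}.
The symbol $\doteq$ denotes equality up to a non-zero constant which depends only on the normalizations of the measures and of the transfer factors.

\subsection{Transfer factors}
Let $v$ be infinite.
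If $|b|_w>2$ at some real place $w\mid v$, then $t(b)$ corresponds to no element of $G(k_v)$, and no element of $Q(k_v)$ has trace $b$.
So both sides of Lemma \ref{lem:infinite}.(1) vanish.
It suffices to consider the maximally compact torus $\tilde T_v$ of $\tilde H(k_v)$.
For $v\neq v_0$, it is given by $|x_i|=1$ for all $i$.
For $v=v_0$, we number the embeddings of $L$ so that it is given by $|x_0|=|x_1|=1$ and $x_3=\bar x_2$.
In both cases $\tilde T_v$ is connected.

Fix an admissible embedding of the corresponding torus of $H$ into $G$ over $k_v$.
For $x\in\tilde T_v$, write $t$ and $\gamma$ for its images in $H(k_v)$ and $G(k_v)$.
In $G(k_v)$, a strongly regular stable class is a single conjugacy class.
This is clear for a compact connected group.
In $\SO_0(7,1)$, there is one class of Cartan subgroups, and its real Weyl group, of order $48$, is the full Galois-fixed subgroup of $W$.
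Therefore
\[
f_v^H(t)=\Delta_v(t,\gamma)\,O_\gamma(f_v).
\]
Let $D_G$ and $D_H=\prod_i(x_i-x_i^{-1})$ be the Weyl denominators $\prod_{\beta>0}(\beta^{1/2}-\beta^{-1/2})$.
The half sum of the positive roots of $G$ is $x_0^5x_1x_2x_3$, so $D_G$ is a Laurent polynomial in the $x_i$.
The next lemma is a special case of Shelstad's description of real transfer factors \cite{She}.

\begin{lemma}\label{lem:delta}
We have $\Delta_v(t,\gamma)\doteq D_G(x)/D_H(x)$.
\end{lemma}
\begin{proof}
We use the five factors in \cite[Section 3]{LS}.
Since the embedding is fixed, $\Delta_{\mathrm I}$ and $\Delta_{\mathrm{III}_1}$ are constant, and $\Delta_{\mathrm{III}_2}$ is a quasi-character.
The torus has no real roots.
Take the $\chi$-data $z/|z|$ for the positive imaginary roots, and trivial $\chi$-data for the complex roots.

A pair of imaginary roots $\beta^{\pm1}$ outside $H$ then contributes a constant multiple of $\beta(x)-1$ to $\Delta_{\mathrm{II}}\Delta_{\mathrm{IV}}$.
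A quadruple of complex roots contributes $|\beta(x)|^{-1}(\beta(x)-1)(\overline{\beta(x)}-1)$.
Hence $\Delta_v\doteq\vartheta D_G/D_H$ for a quasi-character $\vartheta$ of $\tilde T_v$.

Since $-1\in W_H$, the element $t^{-1}$ is stably conjugate to $t$.
By (\ref{eq:kappa}), replacing $x$ by $x^{-1}$ multiplies $\Delta_v$ by a constant.
It also preserves $D_G/D_H$.
So $\vartheta^2$ is constant, and $\vartheta=1$ by connectedness.
\end{proof}

\subsection{The compact places}
Let $v\neq v_0$.
Then $O_\gamma(f_v)$ is constant.
Group the terms of the Weyl denominator formula into $W_H$-orbits, as in \cite{GKRS}.
This gives
\begin{equation}\label{eq:compact}
f_v^H(t)\doteq\sum_{(m_0,\dots,m_3)}\pm\chi_{m_0}(x_0)\chi_{m_1}(x_1)\chi_{m_2}(x_2)\chi_{m_3}(x_3).
\end{equation}
The sum is over the twelve $W$-conjugates of $(5,1,1,1)$ with positive entries.
These are the permutations of $(5,1,1,1)$, $(4,2,2,2)$ and $(1,3,3,3)$.

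With $x_0$ fixed by $a$, the right-hand side of (\ref{eq:compact}) is a class function on $Q(k_v)=\SU(2)^3$.
A constant multiple $\phi_v$ of it satisfies $\phi_v^\natural(b)=f_v^H(t(b))$.
Its trace vanishes on representations having a factor of dimension greater than $5$.
On the trivial representation, only $(5,1,1,1)$ contributes, so
\begin{equation}\label{eq:compacttrace}
\tr\mathbf 1(\phi_v)\doteq\chi_5(x_0).
\end{equation}

\subsection{The place $v_0$}
Let $\gamma$ have signed translation length $\ell$ and rotation part $\mathsf m\in\SO(6)$, with angles $\theta_1,\theta_2,\theta_3$.
Comparing roots, we can label the angles so that
\[
x_0=e^{i(\theta_1+\theta_2)/2},\qquad x_1=e^{i(\theta_1-\theta_2)/2},\qquad x_2=\bar x_3=e^{(\ell+i\theta_3)/2}.
\]
Put $c_0(\theta)=1$ and $c_d(\theta)=2\cos d\theta$ for $d\geq1$.
We have $D_G=\pm D_{\SO(6)}\cdot D'$, where
\[
D_{\SO(6)}=\prod_{i<i'}\big(c_1(\theta_i)-c_1(\theta_{i'})\big),\qquad
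D'=\prod_{i=1}^3(2\cosh\ell-2\cos\theta_i).
\]

The restriction of $\Lambda^j\CC^7$ to $\SO(6)$ is $\Lambda^j\CC^6\oplus\Lambda^{j-1}\CC^6$.
On the principal series of $\SO_0(7,1)$ induced from $\tau\otimes e^{ir\ell}$, with $\tau\subset\Lambda^p\CC^6$, the Hodge Laplacian acts by $r^2+(3-p)^2$.
So the trace of $f_{v_0}$ on this principal series is $h_X(r^2+(3-p)^2)$ for $p\in\{j-1,j\}$.
For all other $\tau$, the trace is zero.
By the Paley--Wiener theorem, there are even functions $g_p\in C_c^\infty(\R)$ with
\[
\hat g_p(r)=h_X\big(r^2+(3-p)^2\big).
\]
The traces on the principal series are the Fourier transform of $D'\cdot O_\gamma(f_{v_0})$ on $\SO(6)\times\R$.
By Fourier inversion,
\begin{equation}\label{eq:orbital}
D'\cdot O_\gamma(f_{v_0})\doteq\sum_{p=j-1}^jg_p(\ell)\,\tr(\mathsf m\mid\Lambda^p\CC^6).
\end{equation}

The Weyl character formula for $\SO(6)$ gives
\[
D_{\SO(6)}\cdot\tr(\mathsf m\mid\Lambda^p\CC^6)=\det\big(c_{y_i}(\theta_{i'})\big)_{i,i'},\qquad
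y=\begin{cases}(3,1,0)&p=1;\\(3,2,0)&p=2;\\(3,2,1)&p=3.\end{cases}
\]
Expand the determinant along the column of $\theta_3$.
For $y>y'\geq0$, the minors satisfy
\[
\frac{c_y(\theta_1)c_{y'}(\theta_2)-c_{y'}(\theta_1)c_y(\theta_2)}{(x_0-x_0^{-1})(x_1-x_1^{-1})}=
\begin{cases}
\sum_\pm\chi_{y\pm y'}(x_0)\chi_{y\mp y'}(x_1)&y'>0;\\
\chi_y(x_0)\chi_y(x_1)&y'=0.
\end{cases}
\]
Combining this with Lemma \ref{lem:delta} and (\ref{eq:orbital}), we obtain
\begin{equation}\label{eq:v0}
f_{v_0}^H(t)\doteq\sum_{p=j-1}^j\ \sum_{m=1}^5\ \sum_{d=0}^3E_p(m,d)\,\chi_m(x_1)\,\frac{c_d(\theta_3)\,g_p(\ell)}{|x_2-x_2^{-1}|^2}.
\end{equation}
The coefficients $E_p(m,d)$ depend only on $x_0$.
We need the following values, which are read off from the minors:
\begin{equation}\label{eq:values}
\left\{
\begin{array}{l}
E_3(m,0)=0\text{ for all }m;\\
E_3(1,1)=E_2(1,0)=\chi_5(x_0);\\
E_2(1,1)=E_1(1,0)=E_1(1,1)=0.
\end{array}
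\right.
\end{equation}

By the invariant Paley--Wiener theorem \cite{CD}, there is $\varphi_{d,p}\in C_c^\infty(\SL_2(\CC))$ such that, for all $r\in\CC$,
\[
\tr J(d',r)(\varphi_{d,p})=\begin{cases}\hat g_p(r)&d'=\pm d;\\0&\text{otherwise}.\end{cases}
\]
Fourier inversion shows that $\varphi_{d,p}^\natural\doteq c_d(\theta_3)g_p(\ell)/|x_2-x_2^{-1}|^2$, with a constant independent of $d$, $p$ and $X$.
Define a function on $Q(k_{v_0})=\SU(2)\times\SL_2(\CC)$ by
\[
\phi_{v_0}\doteq\sum_{p,m,d}E_p(m,d)\,\chi_m\otimes\varphi_{d,p},
\]
choosing the constant so that $\phi_{v_0}^\natural(b)=f_{v_0}^H(t(b))$.

\subsection{Proof of Lemma \ref{lem:infinite}}
Put $\phi_{\infty,X}=\otimes_{v\mid\infty}\phi_v$.
Assertion (1) holds by construction.

An irreducible unitary representation of $\SL_2(\CC)$ is trivial, or $J(d,r)$ with $r\in\R$, or $J(0,r)$ with $-1<r^2<0$.
We may take $d\geq0$.
The character of the trivial representation is that of $J(0,i)$ minus that of $J(1,0)$.
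Let $\pi_{v_0}$ be unitary, with $\SU(2)$-component of dimension $m$.
Extend $E_p$ by zero.
Then
\[
\tr\pi_{v_0}(\phi_{v_0})\doteq\sum_{p=j-1}^jE_p(m,d)\,h_X\big(r^2+(3-p)^2\big)
\quad\text{if }\pi_{w_0}=J(d,r).
\]
If $\pi_{w_0}$ is trivial, then
\[
\tr\pi_{v_0}(\phi_{v_0})\doteq\sum_{p=j-1}^j\Big(E_p(m,0)\,h_X\big((3-p)^2-1\big)-E_p(m,1)\,h_X\big((3-p)^2\big)\Big).
\]

Since $E_3(m,0)=0$, every argument of $h_X$ which occurs with a non-zero coefficient is non-negative.
In the first formula, it is zero only if $p=3$, $r=0$ and $d\in\{1,2,3\}$.
As $X\to\infty$, we have $h_X(\lambda)\to0$ for $\lambda>0$, while $h_X(0)=1$.
Hence the limit
\[
e_j(\pi_\infty):=\lim_{X\to\infty}\tr\pi_\infty(\phi_{\infty,X})
\]
exists, and it vanishes unless $\pi_\infty\in\cF_j$.

For every $N$, we have $|h_X(\lambda)|\leq C_N(1+\lambda)^{-N}$, uniformly for $X\geq1$ and $\lambda\geq0$.
Only finitely many values of $d$ and finitely many types at the real places occur.
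Weyl's law for the compact quotient of $Q(\A)$ therefore allows us to pass to the limit term by term in $\tr R_Q(\phi_{\infty,X}\otimes\phi_\fin)$.
This proves (2).

Finally, (\ref{eq:compacttrace}) and (\ref{eq:values}) give, for both $j=2$ and $j=3$,
\[
e_j(\Pi_j)\doteq\prod_{v\mid\infty}\chi_5(x_{0,v})=\Nm_{k/\Q}(a^4-3a^2+1).
\]
This is non-zero because $x_0$ is not a root of unity.
This proves (3). \qed

\end{document}
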